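# A Union Bound for Quantum Simultaneous Decoding and Its Applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a union bound for decoding several messages at once from one quantum state. It gives Gallager's random coding exponent for quantum multiple access channels with any number of senders, with or without entanglement assistance. For Slepian–Wolf coding with quantum side information and any number of encoders, it gives the exact second order region, and the exact reliability function up to the critical rate.

## I. Introduction

Simultaneous decoding recovers several messages in one step. Its classical analysis sorts the errors by the set $S$ of messages that are wrong and bounds each kind as a single-user error. This union bound underlies Gallager's exponent for the multiple access channel (MAC) [2] and the second order Slepian–Wolf (S-W) region [3], [4]. For a quantum receiver, the tests for different sets $S$ do not commute. Combining them is the quantum simultaneous decoding problem [5]. Collins [6] recently showed that the related simultaneous typicality conjecture is false.

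Sen [7] solved the decoding problem at the level of rates. For two senders his error bound has order $\sqrt\epsilon$, where $\epsilon$ is the error of the separate tests. Hayashi and Cai [8] obtained positive exponents for two senders. Cheng [9] bounded the error by one test against a sum of alternatives, but such a test can have a smaller exponent than the separate tests [10]. For one user the refined results are known. Gallager's exponent, conjectured by Burnashev and Holevo [11], was reached in [12]–[14], and the source coding converse and dispersion are in [15], [16]. To our knowledge, their counterparts have remained open even for two users. In this paper we prove them for any number of users. The MAC results are achievability results, and we do not determine the S-W reliability function above the critical rate, where it is open even classically.

Our method comes from the non-asymptotic random binning framework of Yassaee, Aref and Gohari [1]. They decode by sampling from the posterior. Separately, they show that bin indices are nearly uniform by splitting a random pmf into one part of small $L^1$ norm and one of small variance, and they compute the variance by sorting pairs of tuples according to where they agree. We apply this second argument to the *Gram matrix* of the quantum version of their decoder. We sort first and split afterwards, so each $S$ gets its own splitting and no two tests need to be combined.

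Treating each subset separately is also the point of the telescoping trick in multi-user decoupling [17], [18]. Splittings into non-positive pieces appear in privacy amplification [19], and interpolation was used for decoupling exponents in [20].

Section II fixes notation and Section III states the one-shot theorems. Subsections IV-A and IV-B treat S-W coding, and Subsection IV-C treats the MAC.

## II. Definitions

Let $\mathcal V=\{1,\dots,k\}$. Unless stated otherwise, $S$ ranges over the nonempty subsets of $\mathcal V$.

**Definition 1.** An *ensemble* is a family of operators $\omega_i\ge0$ with $\sum_i\operatorname{Tr}\omega_i=1$, indexed by a finite product set $\mathcal I=\prod_{v\in\mathcal V}\mathcal I_v$. Put $\omega=\sum_i\omega_i$. The *pretty good measurement* is $\Pi_i=\omega^{-1/2}\omega_i\omega^{-1/2}$, and its error probability is
$$\mathsf P[\mathcal E]=\sum_{i\ne j}\operatorname{Tr}\omega_i\Pi_j .$$
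We write $i\sim_Sj$ if $\{v:i_v\ne j_v\}=S$.

For commuting $\omega_i$, this measurement is the stochastic likelihood decoder of [1].

**Definition 2.** A *source* is a state $\rho_{X_{\mathcal V}B}=\sum_x|x\rangle\langle x|\otimes\rho_x$, where $x\in\prod_v\mathcal X_v$. We define
$$H_S=H(X_S|X_{S^c}B),\qquad \Gamma_S(s)=\log\sum_{x_{S^c}}\operatorname{Tr}\Big(\sum_{x_S}\rho_x^{1/(1+s)}\Big)^{1+s},$$
$$h_S=\log\rho_{X_{S^c}B}-\log\rho_{X_{\mathcal V}B},\qquad \mathsf V_{SS'}=\operatorname{Tr}\rho\,h_Sh_{S'}-H_SH_{S'} .$$

The ratio $\Gamma_S(s)/s$ is the Petz conditional Rényi entropy $H^\uparrow_{1/(1+s)}(X_S|X_{S^c}B)$. It is nondecreasing in $s$, with limits $H_S$ at $0$ and $H_0^\uparrow$ at infinity.

**Notation.** Quantum systems are finite dimensional and logarithms are natural. Powers and logarithms of positive operators are taken on their supports. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Sizes multiply and rates add: $\mathsf M_S=\prod_{v\in S}\mathsf M_v$ and $R_S=\sum_{v\in S}R_v$. Sums over $i\sim_Sj$ run over ordered pairs.

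## III. One-shot Simultaneous Decoding

The operator $\sqrt{\omega_i}\sqrt{\omega_j}$ measures how easily $i$ and $j$ are confused. Our first theorem bounds the error in terms of any splitting of these operators.

**Theorem 1.** Suppose that for every $S$ and all $i\sim_Sj$,
$$\sqrt{\omega_i}\sqrt{\omega_j}=(F^S_i)^\dagger \tilde F^S_j+Y_{ij}\sqrt{\omega_j}+\sqrt{\omega_i}\,\tilde Y_{ij},\tag{1}$$
where $F_i^S,\tilde F^S_i$ map into a Hilbert space that may depend on $S$. Then
$$\mathsf P[\mathcal E]\le\sum_S\Big[2^{|S|}\sum_i\big(\|F_i^S\|_2^2+\|\tilde F_i^S\|_2^2\big)+3\sum_{i\sim_Sj}\big(\|Y_{ij}\|_2^2+\|\tilde Y_{ij}\|_2^2\big)\Big].$$

**Remark 1.** The first term of (1) plays the role of the atypical part in [1] and is paid for once per index. The other terms play the role of the variance and are paid for once per pair. The splittings for different $S$ need not be related.

*Proof:* See Appendix A. ∎

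We use two splittings. One is built from tests. The other is built from reference operators $\Lambda$, which are free parameters like the mismatched pmf in [1].

**Theorem 2.** (a) For any operators $Z_i^S$, put $\Delta_i^S=(1-Z_i^S)\sqrt{\omega_i}$. Then
$$\mathsf P[\mathcal E]\le\sum_S\Big[2^{|S|+1}\sum_i\|\Delta^S_i\|_2^2+3\sum_{i\sim_Sj}\big(\|(Z^S_j)^\dagger\Delta^S_i\|_2^2+\|(Z^S_j)^\dagger\sqrt{\omega_i}\|_2^2\big)\Big].$$

(b) Let the ensemble be random. For each $S$ choose $\alpha\in[\frac12,1]$ and operators $\Lambda_i\ge0$ that depend on $i$ only through $i_{S^c}$, with $\operatorname{supp}\omega_i\subseteq\operatorname{supp}\Lambda_i$. Suppose that
$$\mathbb E\sum_i\operatorname{Tr}\omega_i^\alpha\Lambda_i^{1-\alpha}\le g_S,\qquad \mathbb E\sum_{i\sim_Sj}\operatorname{Tr}\omega_i^\alpha\Lambda_i^{z}\omega_j^\alpha\Lambda_i^{\bar z}\le g_S\tag{2}$$
for all $z$ with $\operatorname{Re}z=\frac12-\alpha$. Then $\mathbb E\,\mathsf P[\mathcal E]\le\sum_S2^{|S|+1}g_S$.

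**Remark 2.** Every term involves at most two indices, so pairwise independent bins or codewords suffice. Each trace in the second sum of (2) equals $\|\omega_i^{\alpha/2}\Lambda_i^z\omega_j^{\alpha/2}\|_2^2$ and is nonnegative.

*Proof:* For (a), fix $S$ and drop it from the notation. Since $\sqrt{\omega_i}=\Delta_i^\dagger+\sqrt{\omega_i}Z_i^\dagger$ and $\sqrt{\omega_j}=\Delta_j+Z_j\sqrt{\omega_j}$,
$$\sqrt{\omega_i}\sqrt{\omega_j}=\Delta_i^\dagger\Delta_j+(\Delta_i^\dagger Z_j)\sqrt{\omega_j}+\sqrt{\omega_i}\,(Z_i^\dagger\sqrt{\omega_j}).$$
Apply Theorem 1 and exchange $i$ and $j$ in the last sum. For (b), see Appendix B. ∎

## IV. Applications of the Union Bound

### A. Reliability function of S-W coding

Encoder $v$ maps $X_v^n$ to one of $\mathsf M_v$ bins. The decoder holds all bin indices and $B^n$, and must recover $X_{\mathcal V}^n$. Let $\epsilon_n^*$ be the least possible error probability for the source $\rho^{\otimes n}$. Define the critical rate
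$$R_S^{\rm cr}=\inf_{s>1}\frac{\Gamma_S(s)-\Gamma_S(1)}{s-1}.$$

**Theorem 3.** Let $R_S>H_S$ for all $S$, let $\mathsf M_v=\lfloor e^{nR_v}\rfloor$, and put
$$E(R)=\min_S\max_{0\le s\le1}\{sR_S-\Gamma_S(s)\}.$$
Then $\epsilon_n^*\le2\cdot5^ke^{-nE(R)}$ for every $n$. If the minimum is attained by a set $S$ with $R_S<R_S^{\rm cr}$, then
$$\lim_{n\to\infty}-\tfrac1n\log\epsilon_n^*=E(R).$$

**Remark 3.** Monotonicity of $\Gamma_S(s)/s$ gives $R^{\rm cr}_S\ge\Gamma_S(1)$. So if $\Gamma_S(1)>H_S$ for all $S$, the exponent is exact at all interior rates sufficiently near the boundary of the S-W region.

*Proof:*

*Step 1: One-shot random binning.* Assign to each $x_v$ an independent uniform bin $\mathsf b_v(x_v)$. The decoder faces the ensemble $\omega_x=\rho_x\otimes|\mathsf b(x)\rangle\langle\mathsf b(x)|$. If $x\sim_Sx'$, then $\mathsf b(x)=\mathsf b(x')$ with probability $1/\mathsf M_S$.

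Fix $S$ and $s\in[0,1]$. Put
$$\alpha=\frac1{1+s},\qquad\sigma=\sum_{x_S}\rho_x^\alpha,\qquad\Lambda_x=(\sigma/\mathsf M_S)^{1+s}\otimes1 .$$
These operators depend only on $x_{S^c}$. Since $(1+s)(1-\alpha)=s$, the first sum in (2) equals $\mathsf M_S^{-s}e^{\Gamma_S(s)}$.

In the second sum, take the expectation and then extend the sum to all pairs that agree on $S^c$. Since $(1+s)(1-2\alpha)=s-1$, the result is at most
$$\mathsf M_S^{-1}\sum_{x_{S^c}}\operatorname{Tr}\sigma^2(\sigma/\mathsf M_S)^{s-1}=\mathsf M_S^{-s}e^{\Gamma_S(s)}.$$
Theorem 2(b) now gives
$$\mathbb E\,\mathsf P[\mathcal E]\le\sum_S2^{|S|+1}\min_{0\le s\le1}\mathsf M_S^{-s}e^{\Gamma_S(s)}.\tag{3}$$

*Step 2: Blocklength $n$.* The function $\Gamma_S$ is additive over tensor powers, and $\mathsf M_S\ge2^{-|S|}e^{nR_S}$. Hence (3) gives the first claim.

*Step 3: Converse.* We use the sphere-packing bound of [15]. It states that for one encoder with $0<H(X|B)<R<H_0^\uparrow(X|B)$, codes with at most $e^{nR}$ bins satisfy
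$$\limsup_n-\tfrac1n\log\epsilon_n\le\sup_{s\ge0}s\big(R-H^\uparrow_{1/(1+s)}(X|B)\big).$$
Take the set $S$ in the statement. Give $X_{S^c}^n$ to the decoder and merge the encoders in $S$. This cannot increase the optimal error.

We have $H_S<R_S<R_S^{\rm cr}\le H_0^\uparrow(X_S|X_{S^c}B)$. Also $H_S>0$, because $H_S=0$ forces $\Gamma_S\equiv0$ and $R_S^{\rm cr}=0$. So the exponent is at most $\sup_{s\ge0}\{sR_S-\Gamma_S(s)\}$. By the definition of $R_S^{\rm cr}$, no $s>1$ does better than $s=1$. The supremum therefore equals $E(R)$. ∎

### B. Second order region of S-W coding

Fix rates with $R_S\ge H_S$ for all $S$, and let $\mathcal A=\{S:R_S=H_S\}$ be the family of active constraints.

**Theorem 4.** The matrix $(\mathsf V_{SS'})_{S,S'\in\mathcal A}$ is real. Let $(\xi_S)_{S\in\mathcal A}$ be a centered Gaussian vector with this covariance. If $\log\mathsf M_v=nR_v+\sqrt n\,r_v+o(\sqrt n)$ for all $v$, then every limit point of $1-\epsilon_n^*$ lies between
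$$\mathsf P(\xi_S<r_S\ \ \forall S\in\mathcal A)\quad\text{and}\quad\mathsf P(\xi_S\le r_S\ \ \forall S\in\mathcal A).$$

**Remark 4.** The two probabilities agree unless $\mathsf V_{SS}=0=r_S$ for some $S\in\mathcal A$. The theorem reduces to [16] for $k=1$, and to [3], [4] for two classical sources.

We first set up a central limit theorem. For every $S\subseteq\mathcal V$, including $\emptyset$, put
$$K_S=-\log\big(\rho_{X_{S^c}B}+|\mathcal X_S|/n\big)-H(X_{S^c}B),\qquad\hat K_S=\frac1{\sqrt n}\sum_{l=1}^nK_S^{(l)},$$
where $K_S^{(l)}$ acts on copy $l$ and $|\mathcal X_\emptyset|=1$. Let $\tilde\rho=(\rho+1/n)^{\otimes n}$. Then $\rho^{\otimes n}\le\tilde\rho$, $\operatorname{Tr}\tilde\rho=O(1)$, and
$$\tilde\rho=e^{-nH(X_{\mathcal V}B)-\sqrt n\hat K_\emptyset},\qquad\operatorname{Tr}_{X_S^n}\tilde\rho=e^{-nH(X_{S^c}B)-\sqrt n\hat K_S}.\tag{4}$$
These operators are block diagonal in $x$, which now denotes a tuple of sequences. They act by left multiplication on the Hilbert–Schmidt unit vector $\psi=\sqrt{\rho^{\otimes n}}$.

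A *polynomial* $\hat w$ is a finite real linear combination of ordered products $f_1(\hat K_{S_1})\cdots f_m(\hat K_{S_m})$. Here $m\ge0$ and $S_j\in\mathcal A\cup\{\emptyset\}$, and the $f_j$ are real, smooth and compactly supported. The functions and coefficients do not depend on $n$. The *symbol* $w(\eta)$ is obtained by replacing each $\hat K_S$ with a real variable $\eta_S$.

**Lemma 1.** There is a centered real Gaussian vector $(\eta_S)_{S\in\mathcal A\cup\{\emptyset\}}$ such that the variables $\xi_S=\eta_\emptyset-\eta_S$ have covariance $\mathsf V$, and for all polynomials
$$\langle\hat w\psi,\hat w'\psi\rangle\to\mathbb E\,w(\eta)w'(\eta).\tag{5}$$
Moreover, for every $S\subseteq\mathcal V$,
$$\big\|\mathbf 1\{|\hat K_S|>n^{1/4}\}\,\hat w\psi\big\|_2\to0.\tag{6}$$

The lemma is proved in Appendix C.

*Proof of Theorem 4:*

*Step 1: One-shot random binning.* Consider any source $\{\rho'_x\}$ and operators $Z_x^S$ such that
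$$\sum_x\|(1-Z^S_x)\sqrt{\rho'_x}\|_2^2\le\delta_S,\qquad\sum_{x_S}Z_x^S(Z_x^S)^\dagger\le\gamma_S\mathsf M_S\quad\text{for all }x_{S^c}.$$
Apply Theorem 2(a) with the operators $Z_x^S\otimes|\mathsf b(x)\rangle\langle\mathsf b(x)|$. The collision probability is $1/\mathsf M_S$, so
$$\mathbb E\,\mathsf P[\mathcal E]\le\sum_S\big[2^{|S|+1}\delta_S+3\gamma_S(\delta_S+1)\big].\tag{7}$$

*Step 2: Achievability.* Let $O=\{\eta:\eta_\emptyset-\eta_S<r_S\ \forall S\in\mathcal A\}$. We may assume $\mathsf P(O)>0$. Take a smooth product partition of unity of mesh $\kappa$. Let $w$ be the sum of its members supported in the part of $O$ where $\|\eta\|_\infty\le1/\kappa$. As $\kappa\to0$, $w$ converges to $\mathbf 1_O$ pointwise and boundedly.

Fix a small $\kappa$ and order the factors of $w$ arbitrarily. Put $\phi=\hat w\psi/\|\hat w\psi\|_2$ and $\rho'_x=\phi_x\phi_x^\dagger$. By (5), the normalization has a positive limit. We show that (7) tends to zero for this source.

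Suppose that $|f|,|g|\le1$, that $f$ vanishes below $u$, and that $g$ vanishes above $u'$. For $Z=f(\hat K_S)g(\hat K_\emptyset)$, equation (4) gives
$$\sum_{x_S}Z_xZ_x^\dagger\le e^{nH(X_{\mathcal V}B)+\sqrt nu'}f(\hat K_S)\Big(\sum_{x_S}\tilde\rho_x\Big)f(\hat K_S)\le e^{nH_S+\sqrt n(u'-u)}.\tag{8}$$

Let $S\in\mathcal A$. The support of $w$ is compact and lies in $\{\eta_\emptyset-\eta_S<r_S\}$. A sufficiently fine partition of unity therefore gives a finite sum $\sum_lf_l(\eta_S)g_l(\eta_\emptyset)$ that equals $1$ on this support, with $u'-u<r_S$ in each term. Put $Z^S=\sum_lf_l(\hat K_S)g_l(\hat K_\emptyset)$.

The polynomial $(1-Z^S)\hat w$ has symbol zero, so $\delta_S=\|(1-Z^S)\phi\|_2^2\to0$ by (5). A sum $Z$ of $p$ operators $Z_l$ satisfies $ZZ^\dagger\le p\sum_lZ_lZ_l^\dagger$. Hence (8) allows $\gamma_S\to0$.

For $S\notin\mathcal A$, put $Z^S=\mathbf 1\{\hat K_S\ge-n^{1/4}\}\mathbf 1\{\hat K_\emptyset\le n^{1/4}\}$. Then $\delta_S\to0$ by (6). Also $\gamma_S\to0$ by (8), because $R_S>H_S$.

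By (7), some sequence of codes decodes $\rho'$ with vanishing error. For any code, let $T_x$ be the measurement operator for output $x$ when the bins $\mathsf b(x)$ are received, and let $T=\bigoplus_xT_x$. Then $0\le T\le1$, and the success probability on the true source is $\langle\psi,T\psi\rangle$. For our codes $\langle\phi,T\phi\rangle\to1$, so $\|T\phi-\phi\|_2\to0$. Therefore
$$\langle\psi,T\psi\rangle\ge|\langle\psi,T\phi\rangle|^2=|\langle\psi,\phi\rangle|^2+o(1)\to\frac{(\mathbb Ew)^2}{\mathbb Ew^2}.$$
As $\kappa\to0$, the right side tends to $\mathsf P(O)$.

*Step 3: Converse.* Define $T$ as above for an arbitrary code. Once $x_{S^c}$ is fixed, at most $\mathsf M_S$ bin tuples occur, so $\sum_{x_S}T_x\le\mathsf M_S$.

Consider a member of the partition of unity that is supported in $\{\eta_\emptyset-\eta_S>r_S\}$ for some $S\in\mathcal A$. Order its factors as $\hat a=f(\hat K_S)\,U\,g(\hat K_\emptyset)$, where the contraction $U$ collects the remaining factors. Then $f$ vanishes above some $u$ and $g$ vanishes below some $u'$, with $u'-u>r_S$. By $\rho^{\otimes n}\le\tilde\rho$ and (4),
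$$\hat a\rho^{\otimes n}\hat a^\dagger\le e^{-nH(X_{\mathcal V}B)-\sqrt nu'}f(\hat K_S)^2\le e^{-nH_S-\sqrt n(u'-u)}\;1_{X_S^n}\otimes\operatorname{Tr}_{X_S^n}\tilde\rho .$$
Consequently
$$\|T^{1/2}\hat a\psi\|_2^2\le e^{-nH_S-\sqrt n(u'-u)}\,\mathsf M_S\operatorname{Tr}\tilde\rho\to0 .$$
Let $\hat w$ be the sum of all such members supported in $\|\eta\|_\infty\le1/\kappa$, each counted once. Then
$$\|T^{1/2}\psi\|_2\le\|(1-\hat w)\psi\|_2+o(1)\to\big(\mathbb E(1-w)^2\big)^{1/2}.$$
As $\kappa\to0$, the function $1-w$ converges boundedly to the indicator of $\{\xi_S\le r_S\ \forall S\in\mathcal A\}$. ∎

### C. Multiple access channel

Let $\mathcal N$ be a channel from $A_1\cdots A_k$ to $B$. Sender $v$ has a uniform message in $\{1,\dots,\mathsf M_v\}$, and the messages are independent. Sender $v$ shares copies of a state $\varphi_v$ on $E_vA_v$ with the receiver, who holds $E_v$. Put $\rho=\mathcal N(\bigotimes_v\varphi_v)$ and $\tau_S=\rho_{E_S}=\bigotimes_{v\in S}\tau_v$. For $\alpha=1/(1+s)$, define
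$$\sigma_{S,s}=\operatorname{Tr}_{E_S}\big[\tau_S^{(1-\alpha)/2}\rho^\alpha\tau_S^{(1-\alpha)/2}\big],\qquad Q_S(s)=\operatorname{Tr}\sigma_{S,s}^{1+s}.$$

**Theorem 5.** There is a code whose average error probability satisfies
$$\mathsf P[\mathcal E]\le\sum_S2^{|S|+1}\min_{0\le s\le1}\mathsf M_S^s\,Q_S(s)\tag{9}$$
and
$$\mathsf P[\mathcal E]\le\sum_S2^{|S|+3}\min_{0\le T\le1}\Big[\operatorname{Tr}\rho(1-T)+\mathsf M_S\operatorname{Tr}(\tau_S\otimes\rho_{E_{S^c}B})T\Big].\tag{10}$$
For a classical-quantum MAC $x\mapsto W_x$ with independent inputs $p(x)=\prod_vp_v(x_v)$, no shared state is needed, and
$$Q_S(s)=\sum_{x_{S^c}}p(x_{S^c})\operatorname{Tr}\Big(\sum_{x_S}p(x_S)W_x^{1/(1+s)}\Big)^{1+s}.\tag{11}$$

**Remark 5.** The quantity $Q_S$ is multiplicative. For $n$ channel uses at rates $R_v$, (9) therefore gives the exponent
$$\min_S\max_{0\le s\le1}\{-\log Q_S(s)-sR_S\}$$
with prefactor $2\cdot3^k$. For commuting $W_x$ this is the exponent of [2]. Bound (10) is linear in the errors of the separate tests, which removes the square root in [7].

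*Proof:*

*Step 1: The code.* We use position-based coding, as in [22]. Restrict each $E_v$ to the support of $\tau_v$. Sender $v$ shares $\mathsf M_v$ copies of $\varphi_v$ and transmits its half of copy $m_v$. The receiver faces the ensemble
$$\omega_m=\mathsf M_{\mathcal V}^{-1}\,\rho_{E(m)B}\otimes\tau_{\rm rest}.$$
Here $E(m)$ denotes the registers selected by $m$, and every other register is in its state $\tau_v$. The receiver applies the pretty good measurement.

*Step 2: Proof of (9).* Fix $S$ and $s$, and write $\sigma=\sigma_{S,s}$ and $t=(\mathsf M_S\sigma)^{1+s}$. Put
$$\Lambda_m=\mathsf M_{\mathcal V}^{-1}\,t_{E(m_{S^c})B}\otimes\tau_{\rm rest}.$$
The first sum in (2) equals $\operatorname{Tr}\sigma t^{1-\alpha}=\mathsf M_S^sQ_S(s)$.

Now let $m\sim_Sm'$, and recall that $z+\bar z=1-2\alpha$. A register selected by neither message contributes $\operatorname{Tr}\tau_v^{2\alpha+z+\bar z}=1$. On $E(m_S)$, the powers of $\tau_S$ combine to $\tau_S^{z+\alpha+\bar z}=\tau_S^{1-\alpha}$. Tracing out $E(m_S)$ thus turns the first $\rho^\alpha$ into $\sigma$. By cyclicity, the same holds for $E(m'_S)$ and the second $\rho^\alpha$. Hence
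$$\operatorname{Tr}\omega_m^\alpha\Lambda_m^z\omega_{m'}^\alpha\Lambda_m^{\bar z}=\mathsf M_{\mathcal V}^{-1}\operatorname{Tr}\sigma t^z\sigma t^{\bar z}=\mathsf M_{\mathcal V}^{-1}\mathsf M_S^{s-1}Q_S(s).$$
There are at most $\mathsf M_{\mathcal V}\mathsf M_S$ such pairs, so Theorem 2(b) gives (9).

*Step 3: Proof of (10).* Fix $S$ and $T$, and call the two terms in the bracket $a$ and $b$. Put
$$\bar T=\mathsf M_S\operatorname{Tr}_{E_S}\big[\tau_S^{1/2}T\tau_S^{1/2}\big],\qquad L=(1+\bar T)^{-1/2},$$
so that $\operatorname{Tr}\rho\bar T=b$. Let $Z_m$ be $LT$ acting on $E(m)B$. We have $1-LT=(1-L)+L(1-T)$ and $(1-L)^2\le\bar T/2$. Thus
$$\delta:=\sum_m\|\Delta_m\|_2^2\le\big(\sqrt{b/2}+\sqrt a\big)^2\le\tfrac32(a+b).$$

For $m\sim_Sm'$, both $\omega_m$ and $\Delta_m\Delta_m^\dagger$ have the tensor factor $\tau_S$ on $E(m'_S)$. Averaging $Z_{m'}Z_{m'}^\dagger$ against this factor gives at most $L\bar TL/\mathsf M_S$, because $T^2\le T$. Since $L\bar TL\le1$ and $L\bar TL\le\bar T$, the two pair sums in Theorem 2(a) are at most $\delta$ and $b$. The contribution of $S$ is therefore at most
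$$(2^{|S|+1}+3)\delta+3b\le2^{|S|+3}(a+b).$$

*Step 4: Removing the shared state.* For a classical-quantum MAC, take $\varphi_v=\sum_xp_v(x)|xx\rangle\langle xx|$. This gives (11). The shared registers now hold a random codebook, and some fixed codebook performs at least as well as the average. ∎

## Appendix A: Proof of Theorem 1

We need a variant of the Powers–Størmer inequality.

**Lemma 2.** If $G,D\ge0$ and $G-D=N+Y\sqrt D+\sqrt D\,\tilde Y$, then
$$\|\sqrt G-\sqrt D\|_2^2\le2\|N\|_1+3\big(\|Y\|_2^2+\|\tilde Y\|_2^2\big).$$

*Proof:* Put $J=\sqrt G-\sqrt D$, $L=\sqrt G+\sqrt D$ and $d=\|J\|_2$. Since $-L\le J\le L$, the operator
$$\Theta=2\int_0^\infty e^{-uL}Je^{-uL}\,du$$
is well defined and satisfies $-1\le\Theta\le1$ and $L\Theta+\Theta L=2J$. As $G-D=\frac12(LJ+JL)$, we get $\operatorname{Tr}\Theta(G-D)=d^2$.

In an eigenbasis of $L$ on its support, $\Theta_{ab}=2J_{ab}/(l_a+l_b)$. Symmetrizing in $a$ and $b$ gives
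$$\|\Theta L\|_2^2=\sum_{a,b}2|J_{ab}|^2\frac{l_a^2+l_b^2}{(l_a+l_b)^2}\le2d^2 .$$
Since $\sqrt D=(L-J)/2$, it follows that $\|\sqrt D\,\Theta\|_2=\|\Theta\sqrt D\|_2\le cd$, where $c=(1+\sqrt2)/2$. With $y=\|Y\|_2+\|\tilde Y\|_2$,
$$d^2=\operatorname{Tr}\Theta(G-D)\le\|N\|_1+cdy\le\|N\|_1+\tfrac12d^2+\tfrac12c^2y^2 .$$
The claim follows because $y^2\le2(\|Y\|_2^2+\|\tilde Y\|_2^2)$ and $2c^2<3$. ∎

We now use the standard Gram matrix form of the pretty good measurement [21]. Let $A=\sum_i\langle i|\otimes\sqrt{\omega_i}$ and $G=A^\dagger A$. The blocks of $G$ are $G_{ij}=\sqrt{\omega_i}\sqrt{\omega_j}$, and its block diagonal part is $D=\bigoplus_i\omega_i$. Since $AA^\dagger=\omega$, we have $\sqrt G=A^\dagger\omega^{-1/2}A$. Hence $\|(\sqrt G)_{ij}\|_2^2=\operatorname{Tr}\omega_i\Pi_j$, and
$$\mathsf P[\mathcal E]=\sum_{i\ne j}\|(\sqrt G)_{ij}\|_2^2\le\|\sqrt G-\sqrt D\|_2^2.\tag{12}$$

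Let $\mathcal P_v$ erase the blocks with $i_v\ne j_v$. It is a pinching, so it does not increase the trace norm. The map
$$\mathcal M_S=\prod_{v\in S}(\mathrm{id}-\mathcal P_v)\prod_{v\notin S}\mathcal P_v$$
keeps exactly the blocks with $i\sim_Sj$, and it increases the trace norm by a factor of at most $2^{|S|}$.

Put $F^S=\sum_i\langle i|\otimes F_i^S$, define $\tilde F^S$ likewise, and let $N=\sum_S\mathcal M_S\big((F^S)^\dagger\tilde F^S\big)$. By Hölder's inequality,
$$2\|N\|_1\le\sum_S2^{|S|}\big(\|F^S\|_2^2+\|\tilde F^S\|_2^2\big).$$
Let $Y$ and $\tilde Y$ have the off-diagonal blocks $Y_{ij}$ and $\tilde Y_{ij}$, and zero diagonal blocks. Every pair $i\ne j$ belongs to exactly one $S$, so (1) says that $G-D=N+Y\sqrt D+\sqrt D\,\tilde Y$. Lemma 2 and (12) finish the proof. ∎

## Appendix B: Proof of Theorem 2(b)

Fix $S$ and $i\sim_Sj$, and write $\Lambda=\Lambda_i=\Lambda_j$. The function
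$$\Phi(z)=\omega_i^{(1-z)/2}\Lambda^z\omega_j^{(1-z)/2}$$
is entire, and it is bounded on the strip $\frac12-\alpha\le\operatorname{Re}z\le1-\alpha$. The strip contains $0$, and $\Phi(0)=\sqrt{\omega_i}\sqrt{\omega_j}$ by the support condition. The Poisson formula gives
$$\sqrt{\omega_i}\sqrt{\omega_j}=\int\Phi\,d\mu_++\int\Phi\,d\mu_- .$$
Here $\mu_+$ and $\mu_-$ are the parts of the harmonic measure of $0$ on the right and left boundary lines. They depend only on $\alpha$ and have masses $\theta$ and $1-\theta$ for some $\theta\in[0,1]$. If $0$ lies on the boundary, the harmonic measure is a point mass.

*The right line.* Write $\Phi(z)=F_i(z)^\dagger\tilde F_j(z)$, where
$$\tilde F_i(z)=\Lambda_i^{z/2}\omega_i^{(1-z)/2},\qquad F_i(z)=\tilde F_i(\bar z).$$
For $\operatorname{Re}z=1-\alpha$, both have squared norm $\operatorname{Tr}\omega_i^\alpha\Lambda_i^{1-\alpha}$. Regard them as operators $F_i,\tilde F_i$ into the vector-valued space $L^2(\mu_+)$. Then
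$$\int\Phi\,d\mu_+=F_i^\dagger\tilde F_j,\qquad\|F_i\|_2^2=\|\tilde F_i\|_2^2=\theta\operatorname{Tr}\omega_i^\alpha\Lambda_i^{1-\alpha}.$$

*The left line.* Write $\Phi(z)=\omega_i^{1/4}U(z)\omega_j^{1/4}$, where $U(z)=\omega_i^{1/4-z/2}\Lambda^z\omega_j^{1/4-z/2}$. On this line $\operatorname{Re}(\frac14-\frac z2)=\frac\alpha2$. By the Cauchy–Schwarz inequality, $U=\int U(z)\,d\mu_-$ satisfies
$$\|U\|_2^2\le\int\operatorname{Tr}\omega_i^\alpha\Lambda^z\omega_j^\alpha\Lambda^{\bar z}\,d\mu_- .$$

Index rows by eigenvectors of $\omega_i$, with eigenvalues $\lambda_a$. Index columns by eigenvectors of $\omega_j$, with eigenvalues $\lambda'_b$. Define
$$(Y_{ij})_{ab}=\frac{(\lambda_a\lambda_b')^{1/4}}{\sqrt{\lambda_a}+\sqrt{\lambda_b'}}\,U_{ab},$$
with $0/0=0$. Then
$$\omega_i^{1/4}U\omega_j^{1/4}=Y_{ij}\sqrt{\omega_j}+\sqrt{\omega_i}\,Y_{ij},\qquad\|Y_{ij}\|_2\le\tfrac12\|U\|_2 .$$

This is a splitting (1) with $\tilde Y_{ij}=Y_{ij}$. Take expectations in Theorem 1 and use (2). The contribution of $S$ is at most
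$$2^{|S|+1}\theta g_S+\tfrac32(1-\theta)g_S\le2^{|S|+1}g_S.\qquad∎$$

## Appendix C: Proof of Lemma 1

For $S\subseteq\mathcal V$, put $K_S^\circ=-\log\rho_{X_{S^c}B}-H(X_{S^c}B)$ and $c_{SS'}=\operatorname{Tr}\rho K^\circ_SK^\circ_{S'}$.

We first show that $c$ is real on $\mathcal A\cup\{\emptyset\}$. If $S\subseteq S'$, then $c_{SS'}$ is the trace of a product of two Hermitian operators, $\rho_{X_{S^c}B}K^\circ_S$ and $K_{S'}^\circ$. So it is real, and so is its conjugate $c_{S'S}$.

For $S,S'\in\mathcal A$, strong subadditivity gives, with $H_\emptyset=0$,
$$H_S+H_{S'}\le H_{S\cap S'}+H_{S\cup S'}\le R_{S\cap S'}+R_{S\cup S'}=H_S+H_{S'} .$$
Thus strong subadditivity holds with equality. By [23], a state $\rho_{123}$ with $I(1;3|2)=0$ has the form $\bigoplus_jq_j\,\rho_{1\,2_j^L}\otimes\rho_{2_j^R\,3}$ for a decomposition $\bigoplus_j2_j^L\otimes2_j^R$ of system $2$. Hence $\log\rho_{12}+\log\rho_{23}-\log\rho_{123}-\log\rho_2$ vanishes on its support. In our case this reads
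$$K^\circ_{S'}\rho=(K^\circ_{S\cap S'}+K^\circ_{S\cup S'}-K^\circ_S)\rho .$$
So $c_{SS'}$ is real by the nested case. This is the known vanishing of the modular commutator on Markov states [24].

The matrix $c$ is thus a real Gram matrix, and we let $\eta$ have covariance $c$. Since $h_S-H_S=K_\emptyset^\circ-K_S^\circ$, the variables $\eta_\emptyset-\eta_S$ have covariance $\mathsf V$.

The rest is the usual quantum central limit argument [25]. The operator norm of $K_S$ is $O(\log n)$, and $K_S\sqrt\rho=K_S^\circ\sqrt\rho+O(1/n)$. For fixed real $t_1,\dots,t_m$, put
$$u=\prod_je^{\mathrm it_jK_{S_j}/\sqrt n}\sqrt\rho,\qquad\text{so that}\qquad\prod_je^{\mathrm it_j\hat K_{S_j}}\psi=u^{\otimes n}.$$
Taylor expansion and the symmetry of $c$ give
$$\langle\sqrt\rho,u\rangle=1-\frac1{2n}\sum_{j,l}t_jt_l\,c_{S_jS_l}+O\Big(\frac{\log^3n}{n^{3/2}}\Big).$$
Therefore $\langle\psi,u^{\otimes n}\rangle\to\mathbb E\exp(\mathrm i\sum_jt_j\eta_{S_j})$. Each $f_j$ has an integrable Fourier transform. Fourier inversion and dominated convergence, applied to the polynomial $\hat w^\dagger\hat w'$, give (5).

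For (6), note that $u$ is a unit vector with $\|u-\sqrt\rho\|_2=O(\log n/\sqrt n)$. In the product state $u^{\otimes n}$, every $\hat K_S$ therefore has mean and variance $O(\log^2n)$. Chebyshev's inequality gives
$$\big\|\mathbf 1\{|\hat K_S|>n^{1/4}\}\,u^{\otimes n}\big\|_2\to0 .$$
Fourier inversion and dominated convergence extend this to $\hat w\psi$. ∎
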